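\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\NN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\mm}{\mathfrak m}
\newcommand{\tube}{\mathsf T}
\newcommand{\bx}{\mathsf B}
\newcommand{\uu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Tube covers of self-conformal sets]{Nonlinear Self-Conformal Sets of Dimension Greater than One are not Tube-Null}
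\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A planar set is tube-null if it can be covered by strips of arbitrarily small total width. We prove that the attractor of a holomorphic iterated function system which is not conjugate to a self-similar one is tube-null if and only if its Hausdorff dimension is at most one. Above dimension one, it carries a measure whose projections in all directions have uniformly bounded densities. No separation condition is assumed. We give two applications. First, a connected polynomial Julia set is tube-null only if it is a circle or a segment. Second, the limit set of a Kleinian group of critical exponent greater than one, such as the Apollonian gasket, is not tube-null. The main ingredient is an $L^p$ estimate for projections, averaged over the direction, that gains strictly more than $1/p$ derivatives.
\end{abstract}

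\maketitle

\section{Introduction}

\subsection{Background}
A \emph{tube} $\tube\subset\R^2$ of width $w(\tube)$ is the $w(\tube)$-neighbourhood of a line. A set is \emph{tube-null} if, for every $\eps>0$, it can be covered by countably many tubes with $\sum_i w(\tube_i)<\eps$. The notion comes from the localization problem for spherical Fourier means. Carbery, Soria and Vargas \cite{CSV} showed that, given a tube-null subset of the unit ball, there is an $L^2$ function vanishing on the ball whose spherical means diverge on that subset. They also proved that sets of $\sigma$-finite length are tube-null. In the other direction, a set is not tube-null if it carries a probability measure $\nu$ with
\begin{equation}\label{eq:linear}
\nu(\tube)\le C\,w(\tube)\qquad\text{for every tube }\tube.
\end{equation}
This says that all orthogonal projections of $\nu$ have densities with a common bound.

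It has proved difficult to decide which of the familiar fractals of dimension greater than one are tube-null. Harangi \cite{Harangi} showed that the Koch curve is. Py\"or\"al\"a, Shmerkin, Suomala and Wu \cite{PSSW} proved the same for all proper closed $\times N$-invariant sets, including the Sierpi\'nski carpet; see also O'Regan \cite{ORegan}. The known sets of zero area that are \emph{not} tube-null are of a different kind. They include rotationally invariant Cantor sets of dimension above $3/2$ \cite{CSV}, and random sets of every dimension in $[1,2]$, due to Shmerkin and Suomala \cite{SS}; see also Orponen \cite{Orponen}. As far as we know, no self-conformal set of zero area has been shown not to be tube-null.

In this paper we decide the question for all nonlinear self-conformal sets in the plane. We first state this result and its applications, and then the estimate from which they follow.

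\subsection{Tube covers of self-conformal sets}
Let $\Omega\subset\C$ be a bounded simply connected domain. A \emph{conformal IFS} is a finite family $\Phi=\{\varphi_i\}$ of injective holomorphic maps $\Omega\to\Omega$ with $\overline{\varphi_i(\Omega)}\subset\Omega$. Its \emph{attractor} is the unique non-empty compact set $K\subset\Omega$ with $K=\bigcup_i\varphi_i(K)$. We call $\Phi$ \emph{conjugate to self-similar} if there is an injective holomorphic $H:\Omega\to\C$ such that $H\circ\varphi_i=a_iH+b_i$ for all $i$, with $a_i,b_i\in\C$. Throughout, $\dim$ is Hausdorff dimension.

\begin{thm}\label{thm:main}
Let $\Phi$ be a conformal IFS which is not conjugate to self-similar, with attractor $K$. Then $K$ is tube-null if and only if $\dim K\le1$.

More precisely, if $1<t<\dim K$, then $K$ carries a probability measure $\nu$ that satisfies \eqref{eq:linear}, and $\nu(B(x,r))\le Cr^t$ for all $x$ and $r$.
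\end{thm}

The Sierpi\'nski carpet shows that the nonlinearity hypothesis cannot be dropped. The theorem does not address self-similar sets with infinite rotation group, about which \cite{PSSW} raises the corresponding question.

The closest earlier results concern individual projections. Following Hochman and Shmerkin \cite{HS}, Bruce and Jin \cite{BJ} proved that, under a minimality assumption on the rotations, no projection of a self-conformal set has deficient dimension. Algom, Rodriguez Hertz and Wang \cite{ARHW} recently proved that every projection of a nonlinear self-conformal measure of dimension greater than one is absolutely continuous; see Jin and Sahlsten \cite{JS} for self-similar measures in higher dimensions. These results show that all projections of $K$ have positive length. That does not rule out tube-nullity: the carpet projects onto an interval in every direction. The estimates of \cite{ARHW} are in $L^1$, whereas \eqref{eq:linear} is an $L^\infty$ bound that must hold for all lines at once.

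\subsection{Julia sets and limit sets}
The \emph{hyperbolic dimension} of a rational map is the supremum of the dimensions of its compact invariant expanding sets. Theorem~\ref{thm:main} has the following consequences, in which no hyperbolicity or geometric finiteness is required.

\begin{thm}\label{thm:dyn}
\begin{enumerate}
\item If a rational map has hyperbolic dimension greater than one and its Julia set $J$ lies in $\C$, then $J$ is not tube-null.
\item A connected Julia set of a polynomial of degree at least two is tube-null if and only if it is a circle or a segment.
\item If a non-elementary Kleinian group has critical exponent greater than one and its limit set $\Lambda$ lies in $\C$, then $\Lambda$ is not tube-null.
\end{enumerate}
\end{thm}

\subsection{The main technical theorem}
Put $\pi_\theta(z)=\Re(e^{-i\theta}z)$. For a measure $\mu$ on $\C$, write $\mu_\theta$ for its image under $\pi_\theta$, and also for the density of this image when it exists.

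\begin{thm}\label{thm:tech}
Let $\Phi$ be a conformal IFS which is not conjugate to self-similar, and let $1<t<\dim K$. There are $\delta>0$, $p\ge2$, $C<\infty$ and a probability measure $\mu$ on $K$, with $\mu(B(x,r))\le Cr^t$, such that:

\smallskip\noindent\textup{(A) Almost linear tube bound.} For every tube, $\mu(\tube)\le Cw(\tube)^{1-\delta}$.

\smallskip\noindent\textup{(B) Smoothing beyond $1/p$.} For almost every $\theta$ the measure $\mu_\theta$ has a density, and for $|v|\le 1$,
\[
\int_0^{2\pi}\!\!\int_\R|\mu_\theta(x+v)-\mu_\theta(x)|^p\,dx\,d\theta\le C|v|^{1+30\delta}.
\]
\end{thm}

The point of (B) is that the exponent exceeds $1$. It implies that the lines along which the projected densities oscillate at scale $r$ fit into substantially fewer than $1/r$ tubes of width $r$. By (A), these tubes have small total mass. Deleting them at every scale leaves a measure satisfying \eqref{eq:linear}.

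We prove (B) by renormalizing a frequency-localized piece of $\mu_\theta$ through the cylinder maps and averaging over directions. This is the scheme used in $L^1$ in \cite{ARHW}. Here $p$ is large, and we must control the interference between the cylinders met by one line. Each step is a decoupling inequality, iterated in the manner of \L aba's work on Cantor maximal operators \cite{Laba}. The contributions of the cylinders along a line form an exponential sum, which is large for very few frequencies. This brings the exponent in (B) arbitrarily close to $1$. To pass $1$ we use the nonlinearity. The curvature of a renormalized line depends on the earlier letters of the cylinder, and for most curvatures the sum is small for all frequencies simultaneously.

The bounds for these sums come from Shmerkin's inverse theorem \cite{Shmerkin}, used as by Rossi and Shmerkin \cite{RS}. They are related to the flattening theorem for curves of Algom and Orponen \cite{AO}. Combining flattening with non-concentration of derivatives is also the approach of Baker, Khalil and Sahlsten \cite{BKS} to Fourier decay. The deletion of exceptional clusters appears, for random sets, in \cite{Orponen}.

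\subsection{Organization}
Section~\ref{sec:prelim} derives the consequences of nonlinearity that we need. In Section~\ref{sec:thin} we construct a subsystem all of whose slices are thin, and estimate exponential sums along them. Theorem~\ref{thm:tech} is proved in Section~\ref{sec:tech}, Theorem~\ref{thm:main} in Section~\ref{sec:main}, and Theorem~\ref{thm:dyn} in Section~\ref{sec:dyn}. Section~\ref{sec:ex} gives examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Normalized systems}
For a word $w=w_1\cdots w_n$, put $\varphi_w=\varphi_{w_1}\circ\cdots\circ\varphi_{w_n}$ and $\NN_w=\varphi_w''/\varphi_w'$. The chain rule gives
\begin{equation}\label{eq:chain}
\NN_{uv}=(\NN_u\circ\varphi_v)\,\varphi_v'+\NN_v .
\end{equation}
By Koebe's theorem the $\NN_u$ are uniformly bounded on compact sets. Hence, for a left-infinite sequence $\omega$, the functions $\NN_v$ converge along the suffixes $v$ of $\omega$ to a holomorphic function $\NN_\omega$, with error $O(|\varphi_v'|)$.

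Suppose all the $\NN_\omega$ coincide. Then the maps $(\varphi_w-\varphi_w(z_0))/\varphi_w'(z_0)$ converge, as $|w|\to\infty$, to a single injective map $H$. Comparing $w$ with $wi$ shows that $H\circ\varphi_i$ is an affine function of $H$. So, under the hypothesis of Theorem~\ref{thm:main},
\begin{equation}\label{eq:nonlinear}
\text{the functions }\NN_\omega\text{ are not all equal.}
\end{equation}

Let $\DD$ be the closed unit disc. We call a conformal IFS on $B(0,2)$ \emph{normalized} if its maps send $B(0,2)$ into $B(0,1/2)$, the images of $\DD$ are pairwise disjoint, the attractor contains $0$, and \eqref{eq:nonlinear} holds.

\begin{lemma}\label{lem:normal}
Let $\Phi$ and $t$ be as in Theorem~\ref{thm:tech}. After an affine change of coordinate, some finite family of compositions of maps of $\Phi$ is a normalized IFS whose attractor has dimension greater than $t$.
\end{lemma}

\begin{proof}
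Choose $z_0\in K$ and $r_0$ with $\overline B(z_0,3r_0)\subset\Omega$, and a word $w_0$ with $\overline{\varphi_{w_0}(\Omega)}\subset B(z_0,r_0/4)$. By \eqref{eq:chain} and \eqref{eq:nonlinear} there are non-empty words $v,v'$ such that $\NN_{\omega v}\not\equiv\NN_{\omega'v'}$ for all $\omega,\omega'$.

Fix $t<t_1<\dim K$. For small $r$, the set $K$ is covered by cylinders $\varphi_w(K)$ with $|\varphi_w'(z_0)|\asymp r$. Since $\dim K>t_1$, we can select at least $r^{-t_1}$ of these words for which the sets $\varphi_{wv}(\Omega)\cup\varphi_{wv'}(\Omega)$, of diameter $O(r)$, are pairwise disjoint. Take the map $\varphi_{w_0wv'}$ for one selected $w$, and $\varphi_{w_0wv}$ for all the others. Their derivatives on $B(z_0,3r_0)$ are $\gtrsim r$ in modulus, so their attractor has dimension at least $t_1-o(1)$ as $r\to0$. They satisfy \eqref{eq:nonlinear}. Now move a point of this attractor to $0$ and take $r_0$ as the unit of length.
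\end{proof}

From here until the end of Section~\ref{sec:tech}, $\Phi$ is normalized, and
\[
s=\dim K>t>1,\qquad \sigma=s-1\in(0,1].
\]
In this section implicit constants depend only on $\Phi$. Put
\[
r_w=|\varphi_w'(0)|,\qquad \psi_w=\frac{\varphi_w-\varphi_w(0)}{\varphi_w'(0)},
\]
with $\psi_\emptyset(z)=z$. Each $\psi_w$ belongs to the compact class $\cS$ of univalent functions on $B(0,2)$ with $\psi(0)=0$ and $\psi'(0)=1$. On $B(0,3/2)$, the members of $\cS$ are uniformly bi-Lipschitz and have uniformly bounded derivatives of each order.

We use the following standard facts; see \cite{PU}. We have $r_{uv}\asymp r_ur_v$, and $\varphi_w(K)$ is at distance $\gtrsim r_w$ from the rest of $K$. There is a probability measure $\mm$ on $K$ with
\[
\mm(\varphi_wE)=\int_E|\varphi_w'|^s\,d\mm,\qquad \mm(B(x,r))\asymp r^s\quad(x\in K,\ r\le1).
\]
In particular, $O(\rho^{-s})$ words have $r_w\asymp\rho$. There is a continuous $h>0$ on $K$ with $\sum_i|\varphi_i'|^s\,h\circ\varphi_i=h$. The measure $h\mm$ is invariant and ergodic for the map $\mathsf F:K\to K$ given by $\mathsf F\circ\varphi_i=\mathrm{id}$. We write $x|i$ for the word formed by the first $i$ letters in the coding of $x\in K$.

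\subsection{Rotation and curvature}

\begin{lemma}\label{lem:ergodic}
For an integer $k\ne0$, there is no measurable $\chi:K\to\{|z|=1\}$ with $\chi\circ\varphi_i=\chi\,e^{ik\arg\varphi_i'}$ almost everywhere for all $i$. Consequently the map
\[
\mathsf S(x,\theta)=\bigl(\mathsf Fx,\ \theta-\arg\varphi_{x|1}'(\mathsf Fx)\bigr)
\]
of $K\times\R/2\pi\Z$ is ergodic for $h\mm\times d\theta$.
\end{lemma}

\begin{proof}
Suppose $\chi$ exists. By martingale convergence there are words $w_n$ and constants $c_n$ of modulus one with $\chi\circ\varphi_{w_n}-c_n\to0$ in $L^1(\mm)$. Then also $\chi\circ\varphi_{w_nv}-c_n\to0$ for each fixed $v$. By \eqref{eq:chain} and \eqref{eq:nonlinear} we may choose $v,v'$ so that, along a subsequence, $\psi_{w_nv}\to\psi$ and $\psi_{w_nv'}\to\tilde\psi$ with $\psi\ne\tilde\psi$ in $\cS$. Dividing the identities
\[
\chi\circ\varphi_{w_nv}=\chi e^{ik\arg\varphi'_{w_nv}},\qquad
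\chi\circ\varphi_{w_nv'}=\chi e^{ik\arg\varphi'_{w_nv'}}
\]
and passing to the limit, we find that $e^{ik\arg(\psi'/\tilde\psi')}$ is constant on $K$. So the non-constant harmonic function $\arg(\psi'/\tilde\psi')$ takes finitely many values on $K$. This contradicts $s>1$.

For the last claim, expand an invariant function in Fourier series in $\theta$. Each coefficient has constant modulus, by ergodicity of $\mathsf F$. The coefficients with $k\ne0$ then vanish by the first part.
\end{proof}

The next lemma is a non-concentration estimate of the type introduced by Dolgopyat \cite{Dolgopyat}.

\begin{lemma}\label{lem:curv}
There is $\kappa\in(0,1]$ such that, for $y\in K$, every real line $L\subset\C$, and $0<\rho\le\tau\le1$,
\[
\#\{u:\ r_u\asymp\rho,\ \dist(\NN_u(y),L)\le\tau\}\lesssim\tau^\kappa\rho^{-s}.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the set of $y\in K$ for which the points $\NN_\omega(y)$ are collinear. It is closed, and $\varphi_i(Z)\subset Z$ by \eqref{eq:chain}. So $Z$ is empty or equal to $K$. Suppose $Z=K$, and take $g=\NN_\omega-\NN_{\omega'}\not\equiv0$. Then $(g\circ\varphi_i)\varphi_i'=\NN_{\omega i}-\NN_{\omega'i}$ is a real multiple of $g$ at each point of $K$ where $g\neq0$. Hence $\chi=(\bar g/|g|)^2$ contradicts Lemma~\ref{lem:ergodic} with $k=2$.

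Thus $Z$ is empty. By compactness there are $c>0$ and $M$ with the following property. For every $y\in K$ and every line $L$, some word $u$ of length $M$ satisfies $\dist(\NN_{\omega u}(y),L)\ge c$ for all $\omega$.

Let $\mathbb P_y$ be the law on left-infinite sequences under which the probability of ending in $v$ is $|\varphi_v'(y)|^sh(\varphi_vy)/h(y)\asymp r_v^s$. Condition on the last $jM$ letters forming the word $v$, and apply the above property at $\varphi_v(y)$. By \eqref{eq:chain}, with conditional probability bounded below, the preceding $M$ letters force $\dist(\NN_\omega(y),L)\ge c|\varphi_v'(y)|$. There are $\gtrsim\log(1/\tau)-O(1)$ values of $j$ for which this lower bound exceeds $\tau$, whatever $v$ is. Hence
\[
\mathbb P_y\bigl(\dist(\NN_\omega(y),L)\le\tau\bigr)\lesssim\tau^\kappa
\]
for some $\kappa>0$. Each $u$ counted in the lemma determines the event that $\omega$ ends in $u$. These events have probability $\asymp\rho^s$ and bounded overlap, and on them $\dist(\NN_\omega(y),L)\lesssim\tau$.
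\end{proof}

\subsection{Heavy scales}
For $x\in K$ define
\[
\bx(x,\theta,r,\rho)=\{z\in B(x,r):\ \dist(z,x+e^{i\theta}\R)\le\rho r\}.
\]
Call this set \emph{$\eps$-heavy} if its $\mm$-measure exceeds $\rho^{1-\eps}r^s$. We show that, at a typical point, heavy scales are rare in every direction. The argument is in the spirit of \cite{HS}.

\begin{lemma}\label{lem:heavy}
Let $0<\eps<1$, and let $\rho$ be small in terms of $\eps$. For $\mm$-almost every $x$,
\[
\limsup_{n\to\infty}\ \sup_\theta\ \frac1n\,\#\{1\le j\le n:\ \bx(x,\theta,2^{-j},\rho)\text{ is $\eps$-heavy}\}\le\rho^{\eps/2}.
\]
\end{lemma}

\begin{proof}
Since $s>1$, for every $y\in K$ we have
\begin{equation}\label{eq:marstrand}
\int\mm(\bx(y,\theta,r,\rho))\,d\theta\lesssim\int_{B(y,r)}\frac{\rho r}{|z-y|}\,d\mm(z)\lesssim\rho r^s.
\end{equation}
For large $j$, let $i$ be maximal with $2^{-j}\le c\rho r_{x|i}$, where $c$ is a small constant. Then $2^{-j}\asymp\rho r_{x|i}$. Each $i$ arises from $O(1)$ values of $j$, and $i\lesssim j$. Put $y=\mathsf F^ix$. We have $K\cap B(x,2^{-j})\subset\varphi_{x|i}(K\cap B(y,\rho))$. On $B(y,\rho)$, the map $\varphi_{x|i}$ differs from its affine approximation at $y$ by $O(\rho^2r_{x|i})$. Therefore, whenever $|\theta'-\theta|\le\rho$,
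\[
\mm(\bx(x,\theta,2^{-j},\rho))\lesssim r_{x|i}^s\ \mm\bigl(\bx(y,\theta'-\arg\varphi_{x|i}'(y),\rho,C\rho)\bigr).
\]
If the set on the left is $\eps$-heavy, then $\mathsf S^i(x,\theta')$ belongs to
\[
\{(y,\theta):\ \mm(\bx(y,\theta,\rho,C\rho))\ge c'\rho^{1-\eps+s}\}.
\]
By \eqref{eq:marstrand}, this set has measure $\lesssim\rho^\eps$. By Lemma~\ref{lem:ergodic} and Fubini's theorem, there is a finite $\rho$-dense set of angles $\theta'$ such that Birkhoff's theorem applies to its indicator at $(x,\theta')$ for almost every $x$. So the limit superior is $\lesssim\rho^\eps$, which is at most $\rho^{\eps/2}$ for small $\rho$.
\end{proof}

\section{A subsystem with thin slices}\label{sec:thin}

\subsection{Thin families}
Let $R=2^n$, where $n$ is a multiple of an integer $D$. In a translate of the dyadic grid, intervals of length $2^{-iD}$ are said to have \emph{level} $i$, and their subintervals of level $i+1$ are their \emph{children}.

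Consider a finite family $(a_y)$ of real numbers with $|a_y|\lesssim1$ and with $O(1)$ members in each interval of length $1/R$. We call it \emph{$(D,\eps)$-thin} if the following holds for every translate of the grid and every $y$. For all but at most $\eps n/D$ levels $0\le i<n/D$, the level $i$ interval containing $a_y$ has at most $2^{(\sigma+\eps)D}$ children that meet the family.

\begin{lemma}\label{lem:count}
Let $(a_y)$ be $(D,\eps)$-thin, and let $J$ be an interval of length $\ell$, where $1/R\le\ell\lesssim1$. With constants depending on $D$:
\begin{enumerate}
\item For $1/R\le\ell'\le\ell$, the members in $J$ can be covered by $O(R^{2\eps}(\ell/\ell')^\sigma)$ intervals of length $\ell'$. In particular there are $O(R^{2\eps}(R\ell)^\sigma)$ of them.
\item Let $S$ be a set of levels $i<n/D$ with $2^{-iD}\le2^D\ell$. Suppose that, in some translate of the grid, a subfamily in $J$ meets at most one child of each interval with level in $S$. Then this subfamily has $O(R^{2\eps}(R\ell)^\sigma2^{-\sigma D|S|})$ members.
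\end{enumerate}
\end{lemma}

\begin{proof}
Start from one of the $O(1)$ grid intervals of length comparable to $\ell$ that meet $J$. Descend by choosing uniformly among the children that meet the subfamily, until the length is comparable to $\ell'$. Suppose this takes $l$ steps. Each occupied final interval is reached with probability at least $2^{-(\sigma+\eps)Dl-\eps n}$, and $Dl\le n$. This bounds the number of such intervals and proves (1). For (2), take $\ell'=1/R$ and omit the steps in $S$, which offer no choice.
\end{proof}

\subsection{Construction of the subsystem}
Let $W$ be the set of words $y$ with $r_y\le1/R$ that have no proper prefix with this property. Then $r_y\asymp1/R$ and $|W|\asymp R^s$. The cylinders $\varphi_y(K)$, $y\in W$, partition $K$ and are $\gtrsim1/R$ apart. Fix $C_1\ge2$, independent of $R$, such that $\diam\psi(\varphi_y\DD)\le C_1/(2R)$ for all $\psi\in\cS$ and $y\in W$.

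Suppose we are given $\Psi\subset W$ and points $x_y\in\varphi_y(K)$ for $y\in\Psi$. Let $\psi\in\cS$, and let $L=\zeta+\uu\R$ be a line, where $|\uu|=1$ and $\zeta$ is its point nearest to $0$. We call $y\in\Psi$ \emph{near} $(\psi,L)$ if $\dist(\psi(x_y),L)\le C_1/R$. For such $y$, define $a_y\in\R$ by orthogonal projection of $\psi(x_y)$ onto $L$, so that
\begin{equation}\label{eq:slice}
\psi(x_y)=\zeta+a_y\uu+O(1/R),\qquad
|a_y-a_{y'}|\lesssim|x_y-x_{y'}|\lesssim|a_y-a_{y'}|+1/R .
\end{equation}
We call $(a_y)$ the \emph{slice} determined by $(\psi,L)$.

\begin{proposition}\label{prop:subsystem}
For $0<\eps<1$ there is $D_*(\eps)$ with the following property. Fix two pairs $(D,\eps)$ with $D\ge D_*(\eps)$. For every large $n$ divisible by both values of $D$, there are $\Psi\subset W$ with $|\Psi|\asymp R^s$ and points $x_y$ such that every slice is thin for both pairs.
\end{proposition}

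\begin{proof}
Put $\rho=2^{-D}$. Take $D_*$ so large that Lemma~\ref{lem:heavy} applies with $\eps/2$, and that $\rho^{\eps/4}\le\eps/(4D)$. For large $n$, there is a set of $\mm$-measure at least $1/2$ whose points $x$ have the following property for both pairs: for every $\theta$, at most $\eps n/(2D)$ of the sets $\bx(x,\theta,2^{-j},\rho)$, $1\le j\le n$, are $\eps/2$-heavy. Let $\Psi$ consist of the $y\in W$ whose cylinder contains such a point, and let $x_y$ be one. Then $|\Psi|\asymp R^s$.

Consider a slice. The separation of the $x_y$ and \eqref{eq:slice} give $O(1)$ members in each interval of length $1/R$. Fix a near $y$, and put $\theta=\arg(\uu/\psi'(x_y))$. Let $1\le i<n/D$, and suppose $|a_{y'}-a_y|\le2^{-iD}$. Then $|x_{y'}-x_y|\lesssim2^{-iD}$. By Taylor's formula for $\psi$ at $x_y$,
\[
\dist(x_{y'},x_y+e^{i\theta}\R)\lesssim2^{-2iD}+1/R\lesssim\rho2^{-iD}.
\]
So, for an integer $j_0$ depending only on $\Phi$,
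\[
B(x_{y'},\rho2^{-iD})\subset\bx(x_y,\theta,2^{j_0-iD},\rho).
\]
Choose one $y'$ in each occupied child of the level $i$ interval containing $a_y$. The corresponding balls have bounded overlap, and each has measure $\gtrsim(\rho2^{-iD})^s$. Unless the set on the right is $\eps/2$-heavy, the number of occupied children is therefore $\lesssim\rho^{1-\eps/2-s}=2^{(\sigma+\eps/2)D}$. For large $D_*$ this is at most $2^{(\sigma+\eps)D}$, and also $D>j_0$. Including $i=0$, there are at most $\eps n/(2D)+1\le\eps n/D$ exceptional levels.
\end{proof}

\subsection{The inverse theorem and the choice of parameters}
We use the following part of Shmerkin's inverse theorem \cite[Theorem~2.1]{Shmerkin}, with $q=2$. Norms are $\ell^2$ norms, and convolution is on the circle.

\begin{thm}[Shmerkin]\label{thm:inverse}
For every $\eps>0$ and $D_*$ there are $D\ge D_*$ and $\eps'>0$ such that the following holds for all large multiples $m$ of $D$. Let $\lambda,\nu$ be probability measures on $2^{-m}\Z/\Z$ with $\|\lambda*\nu\|_2\ge2^{-\eps'm}\|\lambda\|_2$. After translating each by a multiple of $2^{-m}$, there are sets $A\subset\supp\lambda$ and $B\subset\supp\nu$, and a set $S$ of levels in $[0,m/D)$, such that:
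\begin{enumerate}
\item $\|\lambda|_A\|_2\ge2^{-\eps m}\|\lambda\|_2$, the masses of $\lambda$ on $A$ differ by a factor at most $2$, and $\nu(B)\ge2^{-\eps m}$;
\item at levels in $S$, each interval meeting $B$ has exactly one child meeting $B$;
\item at the other levels, each interval meeting $A$ has at least $2^{(1-\eps)D}$ children meeting $A$.
\end{enumerate}
\end{thm}

We fix the parameters in the following order. With $\kappa$ from Lemma~\ref{lem:curv}, put
\[
\delta=\kappa/1000,\qquad \eps_0=\sigma\delta/10.
\]
Let $D_0\ge D_*(\eps_0)$ and $\eps'$ be given by Theorem~\ref{thm:inverse} for $\eps_0$. Then put
\begin{equation}\label{eq:param}
k=\lceil1/\eps'\rceil+1,\qquad \eps_1=\frac{\sigma\delta}{100k},\qquad p=\lceil10/\eps_1\rceil,\qquad \eps_2=\frac{\delta}{10p},
\end{equation}
and choose an integer $D_2\ge D_*(\eps_2)$. Note that $\eps_2\le\eps_1/1000$. Finally, let $n$ be a large multiple of $D_0D_2$, and set
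\[
R=2^n,\qquad N=R^{1-\delta}.
\]
Let $\Psi$ be given by Proposition~\ref{prop:subsystem} for $(D_0,\eps_0)$ and $(D_2,\eps_2)$.

From now on, implicit constants may depend on all these parameters \emph{except} $R$. We take $R$ large enough to absorb them into any of the fixed small powers of $R$ that occur. Constants that may depend on $R$ are denoted by $C_R$.

\subsection{Exponential sums along a slice}
Write $\mathrm e(x)=e^{2\pi ix}$. In this subsection $(a_y)$ is a slice and $|c_y|\le1$.

\begin{lemma}\label{lem:flat}
Let $J$ be an interval of length $\ell\in[R^{-2/3},R^{-\delta}]$, and put $F(\xi)=\sum_{a_y\in J}c_y\mathrm e(\xi a_y)$. The set of $\xi\in[-R,R]$ with
\begin{equation}\label{eq:large}
|F(\xi)|\ge R^{-2\eps_1}(R\ell)^\sigma
\end{equation}
can be covered by $R^{2\delta}$ intervals of length $1/\ell$.
\end{lemma}

\begin{proof}
Let $n_J$ be the number of members in $J$. By Lemma~\ref{lem:count}, $n_J\lesssim R^{2\eps_2}(R\ell)^\sigma$. We may assume $n_J\ge R^{-2\eps_1}(R\ell)^\sigma$, since otherwise \eqref{eq:large} never holds. Let $m$ be the least multiple of $D_0$ with $M=2^m\ge R\ell$. Let $\nu$ be the law of $\lfloor Ra_y\rfloor/M\bmod1$, where $y$ is uniform among those with $a_y\in J$. We claim that
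\begin{equation}\label{eq:flat}
\|\nu^{*k}\|_2^2\le R^\delta/M.
\end{equation}

All the norms $\|\nu^{*j}\|_2$ lie in $[M^{-1/2},1]$, and they decrease with $j$. By the choice of $k$, some $\lambda=\nu^{*j}$ with $j<k$ satisfies the hypothesis of Theorem~\ref{thm:inverse}. Let $A,B,S$ be as in that theorem. The members in $J$ that correspond to $B$ number at least $R^{-\eps_0-2\eps_1}(R\ell)^\sigma$. The dyadic arcs lift to a translate of the dyadic grid, so Lemma~\ref{lem:count}(2), for the pair $(D_0,\eps_0)$, bounds their number by $O(R^{2\eps_0}(R\ell)^\sigma2^{-\sigma D_0|S|})$. Hence $\sigma D_0|S|\le4\eps_0n$, and
\[
|A|\ge2^{(1-\eps_0)(m-D_0|S|)}\ge MR^{-5\eps_0/\sigma}.
\]
It follows that
\[
\|\lambda\|_2^2\le R^{2\eps_0}\|\lambda|_A\|_2^2\le2R^{2\eps_0}/|A|\le2R^{7\eps_0/\sigma}/M,
\]
which proves \eqref{eq:flat}.

Majorize the indicator of $[-2,2]$ by a non-negative function with compactly supported Fourier transform, and expand $|F|^{2k}$. This bounds $\int_{|\xi|\le2R}|F|^{2k}$ by $O(R)$ times the number of $2k$-tuples in $J$ with
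\[
|a_{y_1}+\dots+a_{y_k}-a_{y_{k+1}}-\dots-a_{y_{2k}}|\lesssim1/R.
\]
By Cauchy--Schwarz, that number is $\lesssim n_J^{2k}\|\nu^{*k}\|_2^2$. So the integral is $\lesssim n_J^{2k}R^\delta/\ell$.

The function $|F|$ has Lipschitz constant $\lesssim\ell n_J$, and \eqref{eq:large} implies $|F(\xi)|\ge R^{-3\eps_1}n_J$. Thus each such $\xi$ is the centre of an interval of length $\gtrsim R^{-3\eps_1}/\ell$ on which $|F|\ge R^{-3\eps_1}n_J/2$. A $1/\ell$-separated set of such $\xi$ therefore has $\lesssim R^{\delta+3\eps_1(2k+1)}$ points. Since $3\eps_1(2k+1)\le\delta/10$, the lemma follows.
\end{proof}

We now allow a quadratic phase and a Lipschitz weight. Call $(b_y)$ \emph{admissible} if $|b_y|\le1$ and $|b_y-b_{y'}|\lesssim|a_y-a_{y'}|+1/R$, with the constant of \eqref{eq:slice}.

\begin{proposition}\label{prop:parabola}
Let $\cE$ be the set of $(\xi,\eta)\in\R^2$, with $|\xi|,|\eta|\lesssim N$, such that
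\[
\Bigl|\sum_yc_yb_y\,\mathrm e(\xi a_y+\eta a_y^2)\Bigr|\ge R^{\sigma-\eps_1}
\]
for some admissible $(b_y)$. Then:
\begin{enumerate}
\item for every $\eta$, the set $\{\xi:(\xi,\eta)\in\cE\}$ has measure $\lesssim R^{4\delta}$;
\item the projection of $\cE$ to the $\eta$-axis can be covered by $R^{5\delta}$ intervals of length $R^{3/4}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Partition $\R$ into intervals of length $\ell$, where $\ell=R^{-\delta}$ or $R^{-2/3}$, and let $\cJ$ be the family of occupied ones. By Lemma~\ref{lem:count}, $|\cJ|\lesssim R^{2\eps_2}\ell^{-\sigma}$, each $J\in\cJ$ has $\lesssim R^{2\eps_2}(R\ell)^\sigma$ members, and there are $\lesssim R^{\sigma+2\eps_2}$ members in all. Replacing $b_y$ by a constant on each $J$ changes the sum by $O(\ell R^{\sigma+2\eps_2})$. This is negligible compared with $R^{\sigma-\eps_1}$.

For (1), take $\ell=R^{-\delta}$. If $(\xi,\eta)\in\cE$, then for some $J\in\cJ$ the sum with coefficients $c_y\mathrm e(\eta a_y^2)$ satisfies \eqref{eq:large}. By Lemma~\ref{lem:flat}, such $\xi$ fill measure at most $|\cJ|R^{2\delta}/\ell\lesssim R^{4\delta}$.

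For (2), take $\ell=R^{-2/3}$. Let $a_J$ be the centre of $J$, and let $F_J$ be the sum in Lemma~\ref{lem:flat}. On $J$ the phase is $(\xi+2\eta a_J)a_y$, up to a constant and an error $O(R^{-1/3})$. So $(\xi,\eta)\in\cE$ implies
\[
\sum_{J\in\cJ}|F_J(\xi+2\eta a_J)|\ge\tfrac12R^{\sigma-\eps_1}.
\]
Call $J$ \emph{active} if $F_J$ satisfies \eqref{eq:large} at $\xi+2\eta a_J$. The other intervals contribute $O(R^{\sigma-2\eps_1+2\eps_2})$, so $\gtrsim R^{-\eps_1-2\eps_2}\ell^{-\sigma}$ intervals are active. An interval of length $2R^{-1/12}$ meets only $O(R^{2\eps_2-\sigma/12}\ell^{-\sigma})$ members of $\cJ$, which is far fewer. Hence at least $R^{-3\eps_1}|\cJ|^2$ ordered pairs $(J,J')$ are both active and satisfy $|a_J-a_{J'}|\ge R^{-1/12}$.

Fix a pair with this separation. If both are active, Lemma~\ref{lem:flat} confines $2\eta(a_J-a_{J'})$ to a fixed union of $R^{4\delta}$ intervals of length $2R^{2/3}$. So $\eta$ lies in a fixed union of $R^{4\delta}$ intervals of length $R^{3/4}$. By double counting, an $R^{3/4}$-separated subset of the projection of $\cE$ has $\lesssim R^{4\delta+3\eps_1}$ points.
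\end{proof}

\section{Proof of the main technical theorem}\label{sec:tech}

Let $\mu$ be the equal-weight self-conformal measure of the subsystem:
\[
\mu=\frac1{|\Psi|}\sum_{y\in\Psi}(\varphi_y)_\#\mu .
\]
We refer to the elements of $\Psi$ as \emph{blocks}.

\subsection{The tube bound: condition (A)}
There is $C_2\ge1$, independent of $R$, such that $r_v\ge(C_2R)^{-j}$ whenever $v$ is a concatenation of $j$ blocks. Cylinders made of $j$ blocks have mass $|\Psi|^{-j}$ and are $\gtrsim(C_2R)^{-j}$ apart. Since $\log|\Psi|/\log(C_2R)\to s>t$ as $R\to\infty$, we get $\mu(B(x,r))\le C_Rr^t$.

Let $\tube$ have width $w\le1$, and let $l$ be maximal with $w\le(C_2R)^{-l}$. Let $v$ consist of $j<l$ blocks. The similarity taking $\varphi_v$ to $\psi_v$ takes $\tube$ to a tube of width at most $1/R$ around some line $L$. If $\varphi_{vy}(\DD)$ meets $\tube$, then $y$ is near $(\psi_v,L)$. By Lemma~\ref{lem:count}, this happens for $\lesssim R^{\sigma+2\eps_2}$ blocks $y$. Therefore
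\[
\mu(\tube)\le R^{-(1-3\eps_2)l}\le C_Rw^{1-\delta}.
\]

\subsection{A renormalization inequality}
Fix a Schwartz function $f$ such that $\hat f\ge0$ is supported in $[1-R^{-2},1+R^{-2}]$ and $\int\hat f(\xi)\,d\xi/\xi=1$. For a function $b$ on $\DD$, let $\|b\|$ be the sum of its supremum norm and its Lipschitz constant. For continuous $g:\DD\to\R$, define
\[
G(g)=\sup_{\|b\|\le1}\Bigl|\int f(g(z))\,b(z)\,d\mu(z)\Bigr|,\qquad
Q(g)=\int_\R G(g-x)^p\,dx .
\]
Adding a constant to $g$ does not change $Q(g)$. By Jensen's inequality, $Q(g)\le\|f\|_p^p$.

\begin{proposition}\label{prop:step}
Let $T\ge R^4$, $\psi\in\cS$, $\tau\in\C$ with $|\tau|\asymp T$, and $g=\Re(\tau\psi)$. Let
\[
q=\Re(\alpha\psi+\beta\psi^2)+q_0
\]
be a random real function. Here $\alpha$ is uniform on $B(0,N)\subset\C$, the variable $\beta$ is independent of $\alpha$ with $|\beta|\lesssim N$, and $\|q_0\|\le1/R$. Suppose that, for some $\vartheta\in[1/R,1]$,
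\begin{equation}\label{eq:theta}
\mathbb P\bigl(\Re(\beta\uu^2)\in I\bigr)\lesssim\vartheta
\end{equation}
for all unit $\uu\in\C$ and all intervals $I$ of length $R^{3/4}$. Then
\[
\mathbb E\,Q(g+q)\lesssim\vartheta R^{11\delta-p-s}\sum_{y\in\Psi}Q(g\circ\varphi_y)+C_RT^{-2p}.
\]
\end{proposition}

\begin{proof}
Fix $x\in\R$, and consider the slice determined by $\psi$ and the line $L=\{\zeta:\Re(\tau\zeta)=x\}$. For $\|b\|\le1$,
\begin{equation}\label{eq:split}
\int f(g+q-x)\,b\,d\mu=\frac1{|\Psi|}\sum_{y\in\Psi}I_y,\qquad
I_y=\int\bigl(f(g+q-x)\,b\bigr)\circ\varphi_y\,d\mu .
\end{equation}

\medskip\noindent\textbf{Step 1: Blocks that are not near.}
For such $y$ we have $|g(x_y)-x|>C_1|\tau|/R$. By the choice of $C_1$, and since $|q|\lesssim N$, we have $|g+q-x|\ge|g(x_y)-x|/4$ on $\varphi_y(\DD)$. Hence $|I_y|\le C_R|g(x_y)-x|^{-3}$. These terms contribute to \eqref{eq:split} at most some $E(x)$, independent of $b$ and $q$, with $\|E\|_p\le C_RT^{-2}$.

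\medskip\noindent\textbf{Step 2: Freezing the perturbation on a block.}
Put
\[
c_y=\int f(g\circ\varphi_y-x)\,d\mu,\qquad G_y(x)=G(g\circ\varphi_y-x),\qquad G_y^*=G_y+G_y*\varpi,
\]
where $\varpi(u)=R^{-2}(1+R^{-2}|u|)^{-2}$. Then $|c_y|\le G_y^*(x)$ and $\|G_y^*\|_p^p\lesssim Q(g\circ\varphi_y)$. We claim that
\begin{equation}\label{eq:freeze}
\bigl|I_y-c_y\,b(x_y)\,\mathrm e(q(x_y))\bigr|\lesssim R^{-\delta}G_y^*(x).
\end{equation}
Fix a Schwartz function $\chi$ with $\hat\chi=1$ on $[-1,1]$. Then $f$ is reproduced by convolution with $\mathrm e(u)R^{-2}\chi(u/R^2)$. So, for real $X$ and $Y$,
\[
f(X+Y)-\mathrm e(Y)f(X)=\int f(X-u)\,\mathrm e(u+Y)\,R^{-2}\Bigl[\chi\Bigl(\frac{u+Y}{R^2}\Bigr)-\chi\Bigl(\frac u{R^2}\Bigr)\Bigr]du .
\]
Take $X=g\circ\varphi_y-x$ and $Y=q\circ\varphi_y$. The function $Y$ has size $O(N)$ and Lipschitz constant $O(N/R)=O(R^{-\delta})$. For each $u$, the factor multiplying $f(X-u)$ is therefore a function on $\DD$ of norm $\lesssim R^{-1}\varpi(u)$. Thus replacing $f(X+Y)$ by $\mathrm e(Y)f(X)$ changes $I_y$ by $O(R^{-1}(G_y*\varpi)(x))$. Next,
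\[
\bigl\|(\mathrm e(q)b)\circ\varphi_y-\mathrm e(q(x_y))b(x_y)\bigr\|\lesssim R^{-\delta}.
\]
Together these prove \eqref{eq:freeze}.

\medskip\noindent\textbf{Step 3: The sum over the slice.}
We may assume that some block is near, so that $\zeta=O(1)$ in \eqref{eq:slice}. For near $y$, that formula gives
\[
q(x_y)=\text{const}+\xi a_y+\eta a_y^2+O(R^{-\delta}),\qquad
\xi=\Re\bigl((\alpha+2\beta\zeta)\uu\bigr),\quad\eta=\Re(\beta\uu^2).
\]
Define $\Gamma=\Gamma(x)$ by
\[
\Gamma^p=R^{-\sigma}\sum_{y\in\Psi}G_y^*(x)^p .
\]
We may assume $\Gamma>0$. There are $\lesssim R^{\sigma+2\eps_2}$ near blocks, so H\"older's inequality gives
\begin{equation}\label{eq:holder}
\sum_{y\text{ near}}G_y^*(x)\lesssim R^{\sigma+2\eps_2}\Gamma .
\end{equation}
The errors in \eqref{eq:freeze} and in the phase thus total $O(R^{\sigma-\eps_1}\Gamma)$. The blocks with $|c_y|>R^{\eps_1/2}\Gamma$ contribute to the main term at most
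\[
(R^{\eps_1/2}\Gamma)^{1-p}\sum_y|c_y|^p\le R^{\sigma-\eps_1/2}\Gamma .
\]
Apply Proposition~\ref{prop:parabola} to the remaining coefficients, divided by $R^{\eps_1/2}\Gamma$. The weights $b(x_y)$ are admissible by \eqref{eq:slice}. The resulting set $\cE$ depends on $x$, but not on $b$ or $q$. Since $|\Psi|\asymp R^{1+\sigma}$, we obtain
\[
G(g+q-x)\lesssim E(x)+
\begin{cases}
R^{-1-\eps_1/2}\,\Gamma,&(\xi,\eta)\notin\cE,\\
R^{-1+2\eps_2}\,\Gamma,&(\xi,\eta)\in\cE,
\end{cases}
\]
where the second case uses only \eqref{eq:holder}.

\medskip\noindent\textbf{Step 4: Averaging.}
Given $\beta$, the variable $\eta$ is fixed and $\xi$ has density $O(1/N)$. By Proposition~\ref{prop:parabola} and \eqref{eq:theta},
\[
\mathbb P\bigl((\xi,\eta)\in\cE\bigr)\lesssim R^{5\delta}\vartheta\cdot R^{4\delta}/N=\vartheta R^{10\delta-1}.
\]
By \eqref{eq:param}, $p\eps_1/2\ge5$ and $2p\eps_2\le\delta$. Hence
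\[
\mathbb E\,G(g+q-x)^p\lesssim E(x)^p+\vartheta R^{11\delta-1-p}\,\Gamma(x)^p .
\]
Integrating in $x$ and using $1+\sigma=s$ completes the proof.
\end{proof}

\subsection{Iteration and the gain from curvature}
For powers of two $T\ge1$ and $\rho\le1$, define
\[
\cA(T,\rho)=T^{p-2}\rho^s\sum_{w:\ \rho/2<r_w\le\rho}\ \int_{T\le|\tau|\le2T}Q(\Re(\tau\psi_w))\,d\tau .
\]
Here $d\tau$ is area measure, and the sum is over all words in the alphabet of $\Phi$. Let $\cA^-(T,\rho)$ be the maximum of $\cA(T',\rho')$ over powers of two with
\[
R^{-1.1}\le T'/T\le R^{-0.9},\qquad R^{-1.1}\le\rho'/\rho\le R^{-0.9}.
\]

\begin{proposition}\label{prop:rec}
For $T\ge R^4$ we have
\begin{align}
\cA(T,\rho)&\le R^{12\delta}\cA^-(T,\rho)+C_RT^{-1},\label{eq:rec1}\\
\cA(T,\rho)&\le R^{-\kappa/6}\cA^-(T,\rho)+C_RT^{-1}\qquad\text{if }\rho T\le1.\label{eq:rec2}
\end{align}
\end{proposition}

\begin{proof}
We use two elementary facts. First, for a non-negative function $P$ and $\alpha$ uniform on $B(0,N)$,
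\begin{equation}\label{eq:avg}
\int_{T\le|\tau|\le2T}P(\tau)\,d\tau\le\int_{T/2\le|\tau|\le3T}\mathbb E\,P(\tau+\alpha)\,d\tau .
\end{equation}
Second, $\tau\psi_w\circ\varphi_y$ equals $\tau'\psi_{wy}$ plus a constant, where $\tau'=\tau\varphi_{wy}'(0)/\varphi_w'(0)$. Hence, for $y\in\Psi$,
\begin{equation}\label{eq:cov}
\int_{T/2\le|\tau|\le3T}Q(\Re(\tau\psi_w)\circ\varphi_y)\,d\tau
\lesssim R^2\int_{|\tau'|\asymp T/R}Q(\Re(\tau'\psi_{wy}))\,d\tau'.
\end{equation}

To prove \eqref{eq:rec1}, apply \eqref{eq:avg}, then Proposition~\ref{prop:step} with $\psi=\psi_w$, $\beta=0$, $q_0=0$ and $\vartheta=1$, and then \eqref{eq:cov}. This gives
\[
\cA(T,\rho)\lesssim R^{11\delta}\Bigl(\frac TR\Bigr)^{p-2}\Bigl(\frac\rho R\Bigr)^s\sum_{w,y}\int_{|\tau'|\asymp T/R}Q(\Re(\tau'\psi_{wy}))\,d\tau'+C_RT^{-p}.
\]
Each word $wy$ has $r_{wy}\asymp\rho/R$ and occurs $O(1)$ times. So the first term is $\lesssim R^{11\delta}\cA^-(T,\rho)$.

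Now suppose $\rho T\le1$. Write each $w$ in the sum as $uv$, where $v$ is its shortest suffix with $r_v\le N/T$. Then $r_v\asymp N/T$ and $r_u\asymp\rho_1$, where $\rho_1=\rho T/N\le1/N$. Let $U$ be the set of all words with $C^{-1}\rho_1\le r_u\le C\rho_1$. We take the constant $C$ so large that $U$ contains all these prefixes and $|U|\asymp\rho_1^{-s}$.

Fix $v$ and $u'\in U$, and put $\psi=\psi_{u'v}$ and $y_0=\varphi_v(0)\in K$. Taylor's formula for $\varphi_u$ at $y_0$ gives
\[
\psi_{uv}=\psi_v+\tfrac12\varphi_v'(0)\,\NN_u(y_0)\,\psi_v^2+O(r_v^2).
\]
This holds uniformly on $B(0,3/2)$, hence also in the Lipschitz norm on $\DD$. Subtracting the same formula for $u'$, we get, for $|\tau|\asymp T$ and $|\alpha|\le N$,
\[
(\tau+\alpha)\psi_{uv}=\tau\psi+\alpha\psi+\beta_u\psi^2+O(N^2/T),\qquad
\beta_u=\tfrac12\tau\varphi_v'(0)\bigl(\NN_u(y_0)-\NN_{u'}(y_0)\bigr).
\]
The error has norm at most $1/R$, and $|\beta_u|\lesssim N$.

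Let $u$ be uniform in $U$. Since $|\tau\varphi_v'(0)|\asymp N$, the event in \eqref{eq:theta} confines $\NN_u(y_0)$ to a strip of width $O(R^{3/4}/N)\le R^{-1/5}$. By Lemma~\ref{lem:curv}, \eqref{eq:theta} holds with $\vartheta=R^{-\kappa/5}$. So \eqref{eq:avg}, Proposition~\ref{prop:step} and \eqref{eq:cov} give
\begin{multline*}
\frac1{|U|}\sum_{u\in U}\int_{T\le|\tau|\le2T}Q(\Re(\tau\psi_{uv}))\,d\tau\\
\lesssim R^{11\delta-\kappa/5+2-p-s}\sum_{y\in\Psi}\int_{|\tau'|\asymp T/R}Q(\Re(\tau'\psi_{u'vy}))\,d\tau'+C_RT^{2-2p}.
\end{multline*}
Sum this over $u'\in U$ and over $v$, and multiply by $T^{p-2}\rho^s$. There are $O(\rho^{-s})$ pairs $(u',v)$. Each word $u'vy$ has $r_{u'vy}\asymp\rho/R$ and occurs $O(1)$ times, because $r_v$ and $r_y$ are prescribed up to constants. We obtain
\[
\cA(T,\rho)\lesssim R^{11\delta-\kappa/5}\cA^-(T,\rho)+C_RT^{-p},
\]
which implies \eqref{eq:rec2}.
\end{proof}

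\subsection{Conclusion of proof: condition (B)}
The number $R$ is now fixed, and constants may depend on it. For $T<R^4$, the bound $Q\le\|f\|_p^p$ shows that $\cA(T,\rho)$ is bounded uniformly in $\rho$.

We first claim that
\begin{equation}\label{eq:regime1}
\cA(T,\rho)\le C\,T^{-\kappa/10}\qquad\text{when }\rho T\le1 .
\end{equation}
This follows from \eqref{eq:rec2} by induction on $T$. Indeed, the condition $\rho T\le1$ passes to $(T',\rho')$, and $R^{-\kappa/6}R^{0.11\kappa}\le1/2$. Each use of \eqref{eq:rec1} divides $\rho T$ by at least $R^{1.8}$. So two uses extend \eqref{eq:regime1}, with a larger constant, to $\rho T\le R^3$.

Next we claim that
\[
\cA(T,\rho)\le C'\,T^{-\kappa/10}(\rho T)^{0.07\kappa}\qquad\text{when }\rho T\ge1 .
\]
This is already known for $\rho T\le R^3$. If $\rho T>R^3$, then $\rho'T'\ge1$, and the claim follows from \eqref{eq:rec1} by induction on $T$, since
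\[
R^{12\delta}R^{0.11\kappa}R^{-1.8\cdot0.07\kappa}=R^{-0.004\kappa}\le1/2.
\]
Take $\rho=1$ and keep only the empty word. As $0.03\kappa=30\delta$, we get
\begin{equation}\label{eq:final}
T^{p-2}\int_{T\le|\tau|\le2T}Q(\Re(\tau z))\,d\tau\lesssim T^{-30\delta}.
\end{equation}

Put $f_\lambda(x)=\lambda f(\lambda x)$. With $\tau=-\lambda e^{-i\theta}$,
\[
(f_\lambda*\mu_\theta)(x)=\lambda\int f(\Re(\tau z)+\lambda x)\,d\mu(z),
\]
so $\|f_\lambda*\mu_\theta\|_p^p\le\lambda^{p-1}Q(\Re(\tau z))$. For $j\ge0$ define the Littlewood--Paley pieces
\[
\Delta_j\mu_\theta=2\Re\int_{2^j}^{2^{j+1}}f_\lambda*\mu_\theta\,\frac{d\lambda}\lambda .
\]
By \eqref{eq:final} and Jensen's inequality,
\[
\|\Delta_j\mu_\theta\|_{L^p(dx\,d\theta)}\lesssim2^{-j\gamma},\qquad\gamma=(1+30\delta)/p<1.
\]
By the normalization of $f$, the remainder $\mu_\theta-\sum_j\Delta_j\mu_\theta$ is the convolution of $\mu_\theta$ with a fixed Schwartz function. So $\mu_\theta$ has a density for almost every $\theta$. The spectrum of $\Delta_j\mu_\theta$ lies in $|\xi|\le2^{j+2}$, and Bernstein's inequality gives
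\[
\|\mu_\theta(\cdot+v)-\mu_\theta\|_{L^p(dx\,d\theta)}\lesssim|v|+\sum_{j\ge0}\min(1,2^j|v|)\,2^{-j\gamma}\lesssim|v|^\gamma .
\]
This is (B). Together with Lemma~\ref{lem:normal}, it proves Theorem~\ref{thm:tech}.\qed

\section{Tube covers of self-conformal sets}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every self-conformal set has finite Hausdorff measure in its dimension \cite[Theorem~4]{Falconer}. So if $\dim K\le1$, then $K$ has finite length, and it is tube-null by \cite[Proposition~8]{CSV}.

Suppose $1<t<\dim K$, and let $\mu,\delta,p$ be given by Theorem~\ref{thm:tech}. Put
\[
k_j(x)=2^j\max(0,1-2^j|x|),\qquad u_j(\theta,x)=\int k_j(x-\pi_\theta z)\,d\mu(z).
\]
By (A), $u_j$ is Lipschitz in $(\theta,x)$ with constant $\lesssim2^{j(1+\delta)}$. By (B) and Minkowski's inequality,
\[
\iint|u_{j+1}-u_j|^p\,dx\,d\theta\lesssim2^{-j(1+30\delta)}.
\]
Let
\[
Z_j=\{(\theta,x):\ |u_{j+1}(\theta,x)-u_j(\theta,x)|>2^{-\delta j/p}\}.
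\]
Each point of $Z_j$ is the centre of a disc of radius $\asymp2^{-j(1+2\delta)}$ on which $|u_{j+1}-u_j|\ge2^{-\delta j/p}/2$. Hence a $2^{-j}$-separated subset of $Z_j$ has at most
\[
O\bigl(2^{-j(1+30\delta)}\,2^{\delta j}\,2^{2j(1+2\delta)}\bigr)=O\bigl(2^{j(1-25\delta)}\bigr)
\]
points. So the part of $K$ lying on the lines $\{\pi_\theta=x\}$, $(\theta,x)\in Z_j$, is covered by this many open tubes of width $O(2^{-j})$. By (A), their union $E_j$ has $\mu(E_j)\lesssim2^{-24\delta j}$. Choose $j_0$ so that
\[
K_0=K\setminus\bigcup_{j\ge j_0}E_j
\]
has $\mu(K_0)\ge1/2$.

Let $\tube$ be a tube of width $w\le2^{-j_0-2}$ that contains a point $z\in K_0$. Let $e^{i\theta}$ be normal to it, and put $x=\pi_\theta z$. Then $(\theta,x)\notin Z_j$ for all $j\ge j_0$. By telescoping,
\[
u_j(\theta,x)\le2^{j_0}+\sum_{i\ge j_0}2^{-\delta i/p}=:C_0\qquad(j\ge j_0).
\]
Choose $j$ with $4w\le2^{-j}<8w$. On $\tube$ we have $k_j(x-\pi_\theta\,\cdot)\ge2^{j-1}$, so $\mu(\tube)\le16C_0w$. For wider tubes, \eqref{eq:linear} is trivial. Thus $\nu=\mu|_{K_0}/\mu(K_0)$ has the required properties. In particular, every cover of $K$ by tubes has total width bounded below.
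\end{proof}

\section{Julia sets and limit sets}\label{sec:dyn}

The following lemma supplies the nonlinearity in both applications.

\begin{lemma}\label{lem:rigid}
Let $X\subset\widehat\C$ be closed, and let $\Phi$ be a conformal IFS with attractor $K\subset X$ and $\dim K>1$. Suppose that for each $i$ there is a rational map $g_i$ with $g_i\circ\varphi_i=\mathrm{id}$ and $g_i^{-1}(X)=X$. Then $X\cap\C$ is not tube-null.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:main}, we may assume that $H\circ\varphi_i=A_i\circ H$ for an injective holomorphic $H$ and affine contractions $A_i(z)=a_iz+b_i$. We show that $X$ then has interior.

The map $P=H^{-1}$ satisfies $P=g_i\circ P\circ A_i$ on $H(\Omega)$. Iterating this for one $i$ extends $P$ meromorphically to $\C$, and all the identities persist. So the closed non-empty set $P^{-1}(X)$ is invariant under the group generated by the $A_i$. Let $V\subset\C$ be the closure of the subgroup of translations in this group. It is a closed subgroup with $a_iV=V$ and $|a_i|<1$, hence a real subspace.

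Commutators of affine maps are translations, so the $A_i$ induce commuting contractions of $\C/V$. These have a common fixed point, and $H(K)$ therefore lies in a translate of $V$. Since $\dim K>1$, we get $V=\C$. Thus $P^{-1}(X)=\C$ and $\Omega\subset X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
(1) The hyperbolic dimension is the supremum of the dimensions of the attractors of finite systems of inverse branches of iterates, defined on a disc; see \cite[proof of Theorem~3.1]{Rempe}. Passing to compositions as in the proof of Lemma~\ref{lem:normal}, we may take the disc to be a bounded subset of $\C$. Lemma~\ref{lem:rigid} applies with $X=J$.

(2) Circles and segments have finite length, so they are tube-null. Every other connected polynomial Julia set has hyperbolic dimension greater than one, by theorems of Zdunik \cite{Zdunik} and Przytycki \cite{Przytycki}; see also \cite{PZ}. Now use (1).

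(3) By Lemma~\ref{lem:rigid}, it suffices to find an IFS inside the group $\Gamma$ whose attractor has dimension greater than one. We recall the standard construction, using the spherical metric. Let $t>1$ be less than the critical exponent, and let $o$ be the centre of the ball model. For infinitely many $n$, at least $e^{tn}$ elements $\gamma$ satisfy $n\le d(o,\gamma o)<n+1$. Let $x_\gamma$ and $y_\gamma$ be the radial projections of $\gamma o$ and $\gamma^{-1}o$ to the sphere. For fixed $\eps>0$, the map $\gamma$ sends the complement of $B(y_\gamma,\eps)$ into $B(x_\gamma,O(e^{-n}))$, with derivative $\asymp e^{-n}$. By discreteness, each ball of radius $e^{-n}$ contains $x_\gamma$ for $O(1)$ of these elements.

Since $\Gamma$ is non-elementary, compactness gives a finite set $F\subset\Gamma$ and $\eps>0$ such that, for all $x,y$, some $g\in F$ has $d(gx,y)\ge4\eps$. We may assume $4\eps<d(\Lambda,\infty)$. Fix $\eps'>0$ much smaller than $\eps$. A fixed proportion of the elements $\gamma$ have $x_\gamma$ and $y_\gamma$ within $\eps'$ of one pair $x,y$. For the corresponding $g$ and large $n$, the maps $g\gamma$ send $\Omega=B(gx,2\eps)$ into $B(gx,\eps)$. We may select $\gtrsim e^{tn}$ of them with disjoint images. Their attractor lies in $\Lambda$, so $\Omega$ is bounded in $\C$, and it has dimension at least $t-O(1/n)>1$.
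\end{proof}

\section{Explicit examples}\label{sec:ex}

\begin{cor}
The following sets are not tube-null:
\begin{enumerate}
\item the Julia set of $z^2+c$, for every $c$ in the Mandelbrot set other than $0$ and $-2$;
\item every bounded Apollonian gasket;
\item every bounded limit set of a quasi-Fuchsian closed surface group, other than a round circle.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), the Julia set is connected. It is a circle only for $c=0$ and a segment only for $c=-2$, so Theorem~\ref{thm:dyn}(2) applies. In (2), the gasket is the limit set of a geometrically finite Kleinian group with critical exponent $1.305\ldots$; see \cite{McMullen}. In (3), the critical exponent equals the dimension of the limit set, which exceeds one by Bowen's theorem \cite{Bowen}. In both cases Theorem~\ref{thm:dyn}(3) applies.
\end{proof}

The dimension of the Julia set of $z^2+c$ tends to $1$ as $c\to0$ \cite{Ruelle}. So the first family contains explicit Jordan curves, of dimension arbitrarily close to one, that are not tube-null.

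\end{document}
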